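\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}

\allowdisplaybreaks

\newcommand{\abs}[1]{|#1|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Lipschitz extension into uniformly convex spaces}
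\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lipschitz map from $N$ points of a metric space into a Banach space can always be extended to the whole space with a loss of $O(\log N/\log\log N)$. We show that this improves by a power for every target with an equivalent uniformly convex norm. If the source has martingale type $p$ and the target has martingale cotype $q$, the loss is $O((\log N/\log\log N)^{1/p-1/q})$, which is optimal when $p=2$ or $q=2$. In particular, we determine the order of growth of the $N$-point extension constant from $\ell_p$ to $\ell_r$ for $1\leq p<2$ and $1<r\leq 2$. There are similar bounds for doubling sets and for H\"older maps, and the latter answer a question of Naor and Rabani in the negative.

The proof adapts Hyt\"onen's method for singular integrals with finitely many scales. Its main new step shows that a martingale of any length, when observed by only $e^n$ functionals, obeys the same type $2$ estimate as a martingale of length $n$.
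\end{abstract}

\maketitle

\section{Introduction}

The extension of Banach space valued Lipschitz maps is well understood when the source is $2$-uniformly smooth and the target is $2$-uniformly convex. By a theorem of Ball \cite{Ball}, completed in \cite{NPSS}, every Lipschitz map on a subset of such a source extends with a bounded loss in the Lipschitz constant. Uniform convexity of the target alone is not enough: the conclusion already fails from $\ell_2$ to $\ell_r$ when $2<r<\infty$ \cite{Naor01}.

For maps defined on finite sets, however, an extension always exists, and the question is how much it costs. Let $e_N(\X,\Y)$ be the infimum of the constants $L$ such that every $1$-Lipschitz map from at most $N$ points of $\X$ into $\Y$ has an $L$-Lipschitz extension to $\X$. Improving on \cite{JLS}, Lee and Naor \cite{LN} proved that
\begin{equation}\label{eq:LN}
  e_N(\X,\Y)\lesssim\frac{\log N}{\log\log N}
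\end{equation}
for all metric spaces $\X$ and Banach spaces $\Y$. They also obtained the bound $O(\log\lambda)$ for maps defined on a $\lambda$-doubling set. Smaller powers are known in special situations. The oldest example is
\begin{equation}\label{eq:MP}
  \Big(\frac{\log N}{\log\log N}\Big)^{1/p-1/2}\lesssim e_N(\ell_p,\ell_2)\lesssim(\log N)^{1/p-1/2},\qquad 1\leq p<2,
\end{equation}
where the upper bound for $p>1$ is due to Marcus and Pisier \cite{MP} and the rest to Johnson and Lindenstrauss \cite{JL}. The bound $O(\sqrt{\log N})$ holds for all sources if the target is Hilbertian \cite{JL}, or more generally $2$-uniformly convex \cite{MN06}. For all targets, it holds if the source is $L_p$ with $2\leq p<\infty$ \cite{LN,NRen}, while $L_p$ with $1<p<2$ gives $O((\log N)^{1/p})$ \cite{LN}.

Several basic problems were left open by these results; see the survey of Naor and Rabani \cite[Section 1.3]{NRab}. One is to close the gap in \eqref{eq:MP}. For $e_N(\ell_p,\ell_r)$ with $1<p,r<2$, even the exponent was undetermined, and the cited results only place it between $1/p-1/2$ and $1/2$. For a general source and a general uniformly convex target, we are not aware of a published improvement of \eqref{eq:LN}.

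Our aim is to treat these questions together. We take our cue from Hyt\"onen \cite{Hyt}, who showed that a singular integral with $n$ scales, whose trivial bound is $O(n)$, satisfies a bound $O(n^\theta)$ with $\theta<1$ in every uniformly convex space. As there, the geometry enters through the following inequalities.

\begin{definition}\label{def:type}
A Banach space $\X$ has {\em martingale type} $p\in[1,2]$, respectively {\em martingale cotype} $q\in[2,\infty)$, if there is a constant $C$ such that every finite $\X$-valued martingale $(M_j)_{j=0}^T$ with $M_0=0$ satisfies
\begin{equation*}
  \E\norm{M_T}^p\leq C^p\sum_{j=1}^T\E\norm{M_j-M_{j-1}}^p,
  \quad\text{respectively}\quad
  \sum_{j=1}^T\E\norm{M_j-M_{j-1}}^q\leq C^q\,\E\norm{M_T}^q.
\end{equation*}
\end{definition}

Every Banach space has martingale type $1$. A space has an equivalent uniformly convex norm if and only if it has martingale cotype $q$ for some $q<\infty$ \cite{Pisier75}. For $1<p<\infty$, the spaces $\ell_p$ and $L_p$ have martingale type $\min(p,2)$ and martingale cotype $\max(p,2)$.

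Here is our main result; the remaining terminology is fixed in Section \ref{sec:setup}.

\begin{theorem}\label{thm:main}
Let $1\leq p\leq 2\leq q<\infty$. Let $\X$ be a Banach space with martingale type $p$ and $\Y$ a Banach space with martingale cotype $q$. Let $A\subseteq\X$, let $f:A\to\Y$ be $1$-Lipschitz, and put $\theta=1/p-1/q$.
\begin{enumerate}
  \item\label{it:finite} If $A$ has at most $N$ points, $N\geq 3$, then $f$ has an extension $F:\X\to\Y$ with Lipschitz constant $\lesssim(\log N/\log\log N)^\theta$.
  \item\label{it:doubling} If $A$ is $\lambda$-doubling, $\lambda\geq 2$, then $f$ has an extension $F:\X\to\Y$ with Lipschitz constant $\lesssim(\log\lambda)^\theta$.
  \item\label{it:holder} If $p/q\leq\alpha\leq 1$, both statements hold for $\alpha$-H\"older maps and $\alpha$-H\"older constants, with $\theta=\alpha/p-1/q$.
\end{enumerate}
The implied constants depend only on $p$, $q$, $\alpha$ and the martingale type and cotype constants of $\X$ and $\Y$.
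\end{theorem}

Since every metric space is isometric to a subset of a Banach space, the case $p=1$ applies to arbitrary metric sources. Thus both bounds of Lee and Naor improve by a power for every uniformly convex target. Together with known lower bounds, the theorem also gives exact orders of growth. We write $e_N^\alpha$ for the analogue of $e_N$ for $\alpha$-H\"older maps.

\begin{corollary}\label{cor:sharp}
Let $N\geq 3$.
\begin{enumerate}
  \item\label{it:c1} If $1\leq p<2$ and $\Y$ is an infinite-dimensional space with martingale cotype $2$, for instance $\ell_r$ with $1<r\leq 2$, then
  \begin{equation*}
    e_N(\ell_p,\Y)\asymp\Big(\frac{\log N}{\log\log N}\Big)^{1/p-1/2}.
  \end{equation*}
  \item\label{it:c2} If $1<p<\infty$ and $\Y$ runs over the closed subspaces of $\ell_p$, then
  \begin{equation*}
    \sup_{\Y}e_N(\ell_p,\Y)\asymp\Big(\frac{\log N}{\log\log N}\Big)^{\abs{1/p-1/2}}.
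  \end{equation*}
  \item\label{it:c3} If $1/2<\alpha<1$, then $e_N^\alpha(\ell_\infty,\ell_2)\lesssim(\log N/\log\log N)^{\alpha-1/2}$.
\end{enumerate}
\end{corollary}

By \eqref{it:c1}, the lower bound in \eqref{eq:MP} is the correct one. Part \eqref{it:c2} is a nonlinear counterpart of the theorem of Lewis \cite{Lewis} on projections in $L_p$. Part \eqref{it:c3} gives a negative answer to \cite[Question 3]{NRab}, which asks whether $e_N^\alpha(\ell_\infty,\ell_2)\gtrsim(\log N)^{\alpha-1/2}$. The exponent $1/p-1/q$ also appears in the extension theorem of K\"onig, Retherford and Tomczak-Jaegermann \cite{KRT} for linear operators of finite rank.

The idea that we borrow from \cite{Hyt} is that, for martingales with only $n$ steps, H\"older's inequality turns type $p$ and cotype $q$ into type and cotype $2$ at the prices $n^{1/p-1/2}$ and $n^{1/2-1/q}$. The martingales in our problem have unbounded length, and what is finite is the number $e^n$ of functionals that observe them. In Sections \ref{sec:predict} and \ref{sec:few} we reduce this situation to $n$ steps by sampling. The tools for this come from online learning: mirror descent in uniformly smooth spaces \cite{SST}, and chaining for martingales \cite{BDR,RST}. The estimates of Block, Dagan and Rakhlin \cite{BDR}, stated in terms of sequential shattering dimensions, are the closest precedent for Proposition \ref{prop:few} that we know.

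In Sections \ref{sec:bellman} and \ref{sec:single} we obtain an approximate extension as the partial derivative of a function on $\X\times\Y^*$. Azagra, Le Gruyer and Mudarra \cite{ALM} proved Kirszbraun's theorem by differentiating a convex envelope on a product space; we replace the envelope by an extremal problem over martingales, in the manner of Pisier's renorming \cite{Pisier75}. The scales are combined in Section \ref{sec:scales}. The gain of $\log\log N$ there rests on the observation, which also underlies \eqref{eq:LN}, that the balls around a point of a finite set can grow rapidly at only a few scales.

\section{Set-up}\label{sec:setup}

All Banach spaces are real, $B_{\ZZ}$ is the closed unit ball of $\ZZ$, and $B(a,t)$ is the closed ball with centre $a$ and radius $t$. A metric space is {\em $\lambda$-doubling} if each of its balls can be covered by $\lambda$ balls of half the radius. A set is {\em $t$-separated} if its distinct points are at distance at least $t$. The {\em $\alpha$-H\"older constant} of $f$ is the least $L$ with $\norm{f(a)-f(b)}\leq L\norm{a-b}^\alpha$. We prove Theorem \ref{thm:main} directly for $p/q\leq\alpha\leq 1$, and write
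\begin{equation*}
  \theta:=\frac{\alpha}{p}-\frac1q\in[0,1).
\end{equation*}
Implied constants have the dependence stated in the theorem. Second differences are denoted by
\begin{equation*}
  \Delta_h g(z):=g(z+h)+g(z-h)-2g(z).
\end{equation*}

From now on, a {\em martingale} in $\ZZ$ means a finite sum
\begin{equation*}
  M=\sum_{j=1}^T\eps_jx_j,
\end{equation*}
where the $\eps_j$ are independent uniform signs and $x_j\in\ZZ$ is a function of $\eps_1,\ldots,\eps_{j-1}$. We write $M_j$ for the partial sums, and
\begin{equation*}
  S(M):=\Big(\sum_{j=1}^T\norm{x_j}^2\Big)^{1/2}.
\end{equation*}
Given $h\in\ZZ$ and two martingales $M^+,M^-$, their {\em concatenation} is the martingale $\eps_0h+M^{\eps_0}$, where $\eps_0$ is a new sign that is revealed first.

We use two standard facts; see \cite{Pisier75} and \cite[Section 3.5.d]{HNVW}. If $\Y$ has martingale cotype $q<\infty$, then $\Y$ is reflexive and $\Y^*$ has martingale type $q'=q/(q-1)>1$. If $\ZZ$ has martingale type $r$, then
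\begin{equation}\label{eq:L3type}
  \E\norm{M}^3\lesssim\E\Big(\sum_j\norm{x_j}^r\Big)^{3/r}.
\end{equation}
The results of the next two sections will be applied with $(\ZZ,r)=(\X,p)$ and with $(\ZZ,r)=(\Y^*,q')$.

\section{Predicting a functional from finitely many samples}\label{sec:predict}

In this section $\ZZ$ has martingale type $r\in(1,2)$, and $s:=r'\in(2,\infty)$. We first recall Pisier's construction of a smooth convex function.

\begin{lemma}\label{lem:Phi}
There are a constant $\kappa\lesssim 1$ and maps $\Phi:\ZZ\to\R$ and $\Phi':\ZZ\to\ZZ^*$ such that $\Phi(0)=0$, $\Phi(z)\geq\norm{z}^r$, and
\begin{equation*}
  \Phi(z+h)\leq\Phi(z)+\pair{h}{\Phi'(z)}+\kappa\norm{h}^r\qquad\text{for all }z,h\in\ZZ.
\end{equation*}
\end{lemma}

\begin{proof}
Let $C\geq 1$ be as in Definition \ref{def:type}, put $\kappa=2^rC^r$, and define
\begin{equation*}
  \Phi(z):=\sup_M\E\Big(\norm{z+M}^r-\frac{\kappa}{2}\sum_j\norm{x_j}^r\Big).
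\end{equation*}
This function is convex, and $\norm{z}^r\leq\Phi(z)\leq 2^{r-1}\norm{z}^r$. Hence it is continuous and has a subgradient $\Phi'(z)$ at each point. Concatenating almost optimal martingales for $z+h$ and $z-h$ gives $\Delta_h\Phi(z)\leq\kappa\norm{h}^r$. Now use $\Phi(z-h)\geq\Phi(z)-\pair{h}{\Phi'(z)}$.
\end{proof}

The next lemma says that the values of a functional on $m$ successive vectors can be predicted with a small mean square error, given a total of $O(m)$ bits of information about it.

\begin{lemma}\label{lem:predict}
For each integer $m\geq 1$ there are a set $\Lambda_m\subset\Z^m$ with $\log\abs{\Lambda_m}\lesssim m$, and functionals $w_t\in\ZZ^*$, $1\leq t\leq m$, defined as functions of $\ell_1,\ldots,\ell_{t-1}\in\Z$ and $y_1,\ldots,y_{t-1}\in B_{\ZZ}$, with the following property. For all $u\in B_{\ZZ^*}$ and $y_1,\ldots,y_m\in B_{\ZZ}$ there is a code $\ell\in\Lambda_m$, with $\ell_t$ depending only on $u,y_1,\ldots,y_t$, for which
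\begin{equation*}
  \frac1m\sum_{t=1}^m\pair{y_t}{u-w_t}^2\lesssim m^{-2/s}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\delta=m^{-1/s}$, and let $c>0$ satisfy $\kappa c^{r-1}=\frac12$. Define
\begin{equation*}
  \eta_t:=c\,\sgn(\ell_t)\abs{\delta\ell_t}^{s-1},\qquad
  z_t:=\sum_{i\leq t}\eta_iy_i,\qquad w_t:=\Phi'(z_{t-1}).
\end{equation*}
Given $u$, choose the code recursively: put $e_t:=\pair{y_t}{u-w_t}$, and let $\ell_t$ be $e_t/\delta$ rounded towards zero. Then
\begin{equation*}
  \eta_te_t\geq c\abs{\delta\ell_t}^s,\qquad \abs{e_t}\leq\abs{\delta\ell_t}+\delta.
\end{equation*}
The potential $P_t:=\Phi(z_t)-\pair{z_t}{u}$ satisfies $P_0=0$ and $P_t\geq\norm{z_t}^r-\norm{z_t}\geq-1$. By Lemma \ref{lem:Phi} and $(s-1)r=s$,
\begin{equation*}
  P_t-P_{t-1}\leq-\eta_te_t+\kappa\abs{\eta_t}^r\leq-\frac c2\abs{\delta\ell_t}^s.
\end{equation*}
Summing over $t$, we find that $\sum_t\abs{\delta\ell_t}^s\leq 2/c$.

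It follows first that $\sum_t\abs{\ell_t}\leq\sum_t\abs{\ell_t}^s\leq 2m/c$. Let $\Lambda_m$ consist of all $\ell\in\Z^m$ with $\sum_t\abs{\ell_t}\leq 2m/c$. Then
\begin{equation*}
  \abs{\Lambda_m}\leq e^{2m/c}\Big(\sum_{i\in\Z}e^{-\abs{i}}\Big)^m\leq e^{(2/c+1)m}.
\end{equation*}
Secondly, $(\sum_t\abs{e_t}^s)^{1/s}\leq(2/c)^{1/s}+1$. Since there are only $m$ terms, H\"older's inequality gives $\sum_te_t^2\lesssim m^{1-2/s}$.
\end{proof}

\section{Martingales observed by few functionals}\label{sec:few}

If $\ZZ$ has martingale type $r$ and $M$ has $n$ steps, then \eqref{eq:L3type} and H\"older's inequality bound $M$ by $n^{1/r-1/2}S(M)$ in $L_3$. We now obtain the same bound with no restriction on the number of steps.

\begin{proposition}\label{prop:few}
Let $\ZZ$ have martingale type $r\in[1,2]$, let $n\geq 1$, and let $\mathcal U\subset B_{\ZZ^*}$ be a nonempty set with at most $e^n$ elements. Put $\abs{z}:=\max_{u\in\mathcal U}\abs{\pair{z}{u}}$. Then every martingale $M$ in $\ZZ$ satisfies
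\begin{equation*}
  (\E\abs{M}^3)^{1/3}\lesssim n^{1/r-1/2}(\E S(M)^3)^{1/3}.
\end{equation*}
\end{proposition}

We will enlarge the probability space by auxiliary random variables that are independent of the signs. A real sequence $(c_j)$ is called {\em predictable} if $c_j$ is a bounded function of these variables and of $\eps_1,\ldots,\eps_{j-1}$.

\begin{lemma}\label{lem:select}
Let $(c_j(\ell))_j$, $\ell\in\Lambda$, be a finite family of predictable sequences, and let $\ell^*$ be any random element of $\Lambda$. Then
\begin{equation*}
  \E\sum_j\eps_jc_j(\ell^*)\leq\Big(2\log\abs{\Lambda}\cdot\E\sum_jc_j(\ell^*)^2\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
For $t>0$, let $H(\ell):=t\sum_j\eps_jc_j(\ell)-\frac12t^2\sum_jc_j(\ell)^2$. Since $\cosh v\leq e^{v^2/2}$, successive conditioning gives $\E e^{H(\ell)}\leq 1$. By Jensen's inequality,
\begin{equation*}
  \E H(\ell^*)\leq\log\E\sum_{\ell\in\Lambda}e^{H(\ell)}\leq\log\abs{\Lambda}.
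\end{equation*}
Divide by $t$ and optimise.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $1<r<2$ and $s=r'$. Suppose that $S(M)\leq 1$ everywhere, and let $u\in B_{\ZZ^*}$ be any function of all the signs. For each $m\geq 1$ there are predictable sequences $(c_j(\ell))_j$, $\ell\in\Lambda_m$, and a random $\ell^*\in\Lambda_m$, such that
\begin{equation*}
  \E\sum_j\big(\pair{x_j}{u}-c_j(\ell^*)\big)^2\lesssim m^{-2/s}.
\end{equation*}
\end{lemma}

\begin{proof}
We use the quadratic variation as a clock. Let $Q_j:=\sum_{i\leq j}\norm{x_i}^2$ and $I_j:=(Q_{j-1},Q_j]$. Define $y:(0,1]\to B_{\ZZ}$ by $y(\tau):=x_j/\norm{x_j}$ on $I_j$, and $y(\tau):=0$ for $\tau>Q_T$.

Let $J_t:=(\frac{t-1}{m},\frac tm]$ for $1\leq t\leq m$. Choose $\tau_t\in J_t$ uniformly at random, independently of each other and of the signs, and put $y_t:=y(\tau_t)$. For $\ell\in\Lambda_m$ and $\tau\in J_t$, let $w(\tau,\ell)$ be the functional $w_t$ that Lemma \ref{lem:predict} associates with $(\ell_i,y_i)_{i<t}$. Define
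\begin{equation*}
  c_j(\ell):=\frac{1}{\norm{x_j}}\int_{I_j}\pair{y(\tau)}{w(\tau,\ell)}\,d\tau,
\end{equation*}
with $c_j(\ell):=0$ if $x_j=0$. If $\tau\in I_j\cap J_t$, then $\tau_i<\tau\leq Q_j$ for all $i<t$. The restriction of $y$ to $(0,Q_j]$ is determined by $x_1,\ldots,x_j$, hence by $\eps_1,\ldots,\eps_{j-1}$. So $c_j(\ell)$ is predictable.

Let $\ell^*$ be the code of $u$ for the sequence $y_1,\ldots,y_m$, and let $w_t$ now denote the corresponding predictions. Since $I_j$ has length $\norm{x_j}^2$, the Cauchy--Schwarz inequality gives
\begin{equation*}
  \big(\pair{x_j}{u}-c_j(\ell^*)\big)^2\leq\int_{I_j}\pair{y(\tau)}{u-w(\tau,\ell^*)}^2\,d\tau.
\end{equation*}
Once the signs and $\tau_1,\ldots,\tau_{t-1}$ are fixed, so are $u$, $w_t$ and the function $y$, while $\tau_t$ is still uniform in $J_t$. Therefore
\begin{equation*}
\begin{split}
  \E\sum_j\big(\pair{x_j}{u}-c_j(\ell^*)\big)^2
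  &\leq\sum_{t=1}^m\E\int_{J_t}\pair{y(\tau)}{u-w_t}^2\,d\tau\\
  &=\frac1m\sum_{t=1}^m\E\pair{y_t}{u-w_t}^2\lesssim m^{-2/s}.\qedhere
\end{split}
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
The case $r=2$ is \eqref{eq:L3type}, so let $r<2$. We first show that there is an $L$ with $1\leq L\lesssim n^{1/r-1/2}$ such that
\begin{equation}\label{eq:bounded}
  \E\abs{M}\leq L\quad\text{whenever}\quad S(M)\leq 1\text{ everywhere}.
\end{equation}
Choose $u\in\mathcal U\cup(-\mathcal U)$, as a function of the signs, so that $\abs{M}=\sum_j\eps_jd_j$ with $d_j:=\pair{x_j}{u}$. Note that $\sum_jd_j^2\leq 1$. If $r=1$, then \eqref{eq:bounded} follows at once from Lemma \ref{lem:select}.

If $1<r<2$, let $2^K\leq n<2^{K+1}$. For $0\leq k\leq K$, let $c^k=(c_j(\ell^*))_j$ be the sequence given by Lemma \ref{lem:sample} with $m=2^k$. Put $c^{-1}:=0$ and $c^{K+1}:=d$. For each $0\leq k\leq K+1$, the difference $c^k-c^{k-1}$ is selected from a family of $e^{O(2^k)}$ predictable sequences, and
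\begin{equation*}
  \E\sum_j(c_j^k-c_j^{k-1})^2\lesssim 2^{-2k/s}.
\end{equation*}
Applying Lemma \ref{lem:select} to each difference, and using $\frac12-\frac1s=\frac1r-\frac12>0$, we obtain
\begin{equation*}
  \E\abs{M}\lesssim\sum_{k=0}^{K+1}2^{k/2}2^{-k/s}\lesssim n^{1/r-1/2}.
\end{equation*}
This proves \eqref{eq:bounded}.

We conclude by Burkholder's distribution function method \cite{Burk}. Let $M$ be arbitrary, and put $M^*:=\max_j\abs{M_j}$, $Q_j:=\sum_{i\leq j}\norm{x_i}^2$ and $\delta:=1/(54L)$. For $t>0$, let $\nu$ be the first $j$ with $\abs{M_j}>t$, and consider the martingale
\begin{equation*}
  \tilde M:=\sum_j 1_{\{\nu<j,\ Q_j\leq\delta^2t^2\}}\eps_jx_j.
\end{equation*}
It vanishes unless $M^*>t$, and $S(\tilde M)\leq\delta t$ everywhere. Applying \eqref{eq:bounded} conditionally on the signs up to time $\nu$, we get $\E\abs{\tilde M}\leq L\delta t\,\P(M^*>t)$. On the event $\{M^*>3t,\ S(M)\leq\delta t\}$ we have $\abs{M_\nu}\leq 2t$ and $\tilde M_j=M_j-M_\nu$ for $j\geq\nu$, so that $\max_j\abs{\tilde M_j}>t$. By Doob's weak type inequality,
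\begin{equation*}
  \P(M^*>3t)\leq L\delta\,\P(M^*>t)+\P(S(M)>\delta t).
\end{equation*}
Integration against $3t^2\,dt$ gives
\begin{equation*}
  \tfrac1{27}\E(M^*)^3\leq\tfrac1{54}\E(M^*)^3+(54L)^3\,\E S(M)^3,
\end{equation*}
and the first term on the right can be absorbed.
\end{proof}

\section{Bellman functions}\label{sec:bellman}

Throughout this section and the next, we fix $n\geq 1$, a $1$-separated set $A_0\subset\X$ with at least two points and
\begin{equation}\label{eq:growth}
  \abs{A_0\cap B(a,2^j)}\leq e^{(j+4)n}\qquad\text{for all }a\in A_0\text{ and integers }j\geq 0,
\end{equation}
and a $1$-Lipschitz map $f:A_0\to\Y$.

\subsection{Seminorms}
For distinct $a,b\in A_0$, choose $\xi_{ab}\in B_{\X^*}$ so that $\pair{a-b}{\xi_{ab}}=\norm{a-b}$ and $\xi_{ba}=-\xi_{ab}$. To each $a\in A_0$ we attach a seminorm on $\X$ and a seminorm on $\Y^*$:
\begin{equation*}
  \abs{x}_a:=\sup_{b\neq a}\frac{\abs{\pair{x}{\xi_{ab}}}}{\norm{a-b}^{1/3}},\qquad
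  \abs{w}_a:=\sup_{b\neq a}\frac{\abs{\pair{f(a)-f(b)}{w}}}{\norm{a-b}^{4/3}}.
\end{equation*}
They are dominated by the respective norms, since $A_0$ is $1$-separated. Writing $a-b=(a-x)+(x-b)$, we see that $\norm{a-b}^{2/3}\leq\abs{x-a}_a+\abs{x-b}_b$. Hence
\begin{equation}\label{eq:pair}
  \abs{\pair{f(a)-f(b)}{w}}\leq(\abs{x-a}_a+\abs{x-b}_b)^2\abs{w}_a
\end{equation}
for all $a,b\in A_0$, $x\in\X$ and $w\in\Y^*$.

For $(\ZZ,r)$ equal to $(\X,p)$ or $(\Y^*,q')$, we define the cost of a step $h\in\ZZ$, and of a martingale $M=\sum_j\eps_jx_j$ in $\ZZ$, by
\begin{equation*}
  \omega(h):=\min\big(\norm{h}^r,\ n^{2/r-1}\norm{h}^2\big),\qquad V(M):=\sum_j\omega(x_j).
\end{equation*}
It will always be clear from the argument which of the two spaces is meant. Note that $\omega(th)\leq t^r\omega(h)$ for $0\leq t\leq 1$.

\begin{lemma}\label{lem:cost}
There is a constant $1\leq C_1\lesssim 1$ such that, in both spaces,
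\begin{equation*}
  \E\abs{M}_a^3\leq C_1\big(1+\E V(M)^3\big)\qquad\text{for all }a\in A_0\text{ and all martingales }M.
\end{equation*}
\end{lemma}

\begin{proof}
In either space, $\abs{z}_a=\sup_{b\neq a}\norm{a-b}^{-1/3}\abs{\pair{z}{u_b}}$ for some $u_b\in B_{\ZZ^*}$. Grouping the points $b$ according to their distance from $a$, we have
\begin{equation*}
  \abs{z}_a\leq\sum_{j=1}^\infty 2^{-(j-1)/3}\max_{0<\norm{a-b}\leq 2^j}\abs{\pair{z}{u_b}},
\end{equation*}
where an empty maximum is zero. By \eqref{eq:growth}, Proposition \ref{prop:few} and the convergence of $\sum_j2^{-j/3}(j+4)^{1/2}$,
\begin{equation}\label{eq:type2}
  (\E\abs{M}_a^3)^{1/3}\lesssim n^{1/r-1/2}(\E S(M)^3)^{1/3}.
\end{equation}
Split $M$ into two martingales, the first of which keeps the steps with $\omega(x_j)=\norm{x_j}^r$. Applying \eqref{eq:L3type} to the first and \eqref{eq:type2} to the second, we obtain
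\begin{equation*}
  \E\abs{M}_a^3\lesssim\E V(M)^{3/r}+\E V(M)^{3/2}\lesssim 1+\E V(M)^3.\qedhere
\end{equation*}
\end{proof}

We also record that a concatenation $M=\eps_0h+M^{\eps_0}$ with $\norm{h}\leq 1$ satisfies
\begin{equation}\label{eq:concat}
  V(M)^3=\big(V(M^{\eps_0})+\omega(h)\big)^3\leq V(M^{\eps_0})^3+3\big(1+V(M^{\eps_0})\big)^2\omega(h).
\end{equation}

\subsection{Smoothing the seminorms}
On each of the two spaces, define
\begin{equation*}
  U_a(z):=\sup_M\E\big(\abs{z+M}_a^3-8C_1V(M)^3\big).
\end{equation*}

\begin{lemma}\label{lem:U}
We have $\abs{z}_a^3\leq U_a(z)\leq 4\abs{z}_a^3+4C_1$, and
\begin{equation*}
  \Delta_hU_a(z)\lesssim(1+\abs{z}_a)^2\omega(h)\qquad\text{for }\norm{h}\leq 1.
\end{equation*}
\end{lemma}

\begin{proof}
The lower bound comes from $M=0$. By Lemma \ref{lem:cost},
\begin{equation*}
  \E\big(\abs{z+M}_a^3-8C_1V(M)^3\big)\leq 4\abs{z}_a^3+4C_1-4C_1\E V(M)^3.
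\end{equation*}
This proves the upper bound. It also shows that $\E V(M)^3\lesssim(1+\abs{z}_a)^3$ for every $M$ that comes within $1$ of the supremum.

Let $0<\eta\leq 1$, and let $M^\pm$ come within $\eta$ of the supremum at $z\pm h$. Since $\abs{h}_a\leq 1$, we have $\E(1+V(M^\pm))^2\lesssim(1+\abs{z}_a)^2$. Testing $U_a(z)$ with the concatenation and using \eqref{eq:concat},
\begin{equation*}
  U_a(z)\geq\tfrac12\big(U_a(z+h)+U_a(z-h)\big)-\eta-C(1+\abs{z}_a)^2\omega(h)
\end{equation*}
with $C\lesssim 1$. Let $\eta\to 0$.
\end{proof}

\subsection{A function on the product space}
A {\em configuration} is a triple $\Gamma=(a,M,M')$, where $M$ is a martingale in $\X$, $M'$ is a martingale in $\Y^*$ built on the same finite sequence of signs, and $a\in A_0$ is any function of these signs. For $(x,w)\in\X\times\Y^*$, let
\begin{equation*}
\begin{split}
  J_\Gamma(x,w):=\E\Big(&\pair{f(a)}{w+M'}+U_a(x+M-a)+325\,U_a(w+M')\\
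  &+C_1V(M)^3+C_1V(M')^3\Big),
\end{split}
\end{equation*}
and define
\begin{equation*}
  G(x,w):=\inf_\Gamma J_\Gamma(x,w).
\end{equation*}
We estimate $G$ on the convex sets
\begin{equation*}
  D_b:=\{(x,w):\norm{x-b}\leq 5,\ \norm{w}\leq 1\},\qquad b\in A_0.
\end{equation*}

\begin{proposition}\label{prop:G}
For every $b\in A_0$,
\begin{equation}\label{eq:G1}
  \abs{G(x,w)-\pair{f(b)}{w}}\lesssim 1\qquad\text{for }(x,w)\in D_b.
\end{equation}
If $h=(k,l)\in\X\times\Y^*$ with $\norm{k}\leq 1$, and both points $z\pm h$ lie in $D_b$, then
\begin{equation}\label{eq:G2}
  \abs{\Delta_hG(z)}\lesssim\omega(k)+\omega(l).
\end{equation}
\end{proposition}

\begin{proof}
Let $(x,w)\in D_b$. The configuration $(b,0,0)$ gives the upper bound in \eqref{eq:G1}. For an arbitrary configuration, write
\begin{equation*}
  \rho:=\abs{x+M-a}_a,\qquad\rho':=\abs{w+M'}_a,\qquad t:=\rho+\abs{M}_b+5.
\end{equation*}
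We apply \eqref{eq:pair} at the points $x+M$ and $w+M'$, and then the elementary inequalities $t^2\rho'\leq t^3/18+18^2\rho'^3$ and $t^3\leq 9(\rho^3+\abs{M}_b^3+5^3)$. This gives
\begin{equation*}
  \abs{\pair{f(a)-f(b)}{w+M'}}\leq t^2\rho'\leq\tfrac12\big(\rho^3+\abs{M}_b^3+5^3\big)+324\,\rho'^3.
\end{equation*}
Since $b$ is not random, $\E\pair{f(b)}{w+M'}=\pair{f(b)}{w}$, and Lemma \ref{lem:cost} applies to $\abs{M}_b$. Together with the lower bound in Lemma \ref{lem:U}, we obtain
\begin{equation*}
  J_\Gamma(x,w)\geq\pair{f(b)}{w}-\tfrac12(5^3+C_1)+\tfrac12\E\big(\rho^3+\rho'^3+V(M)^3+V(M')^3\big).
\end{equation*}
This completes the proof of \eqref{eq:G1}. It also shows that
\begin{equation}\label{eq:moments}
  \E\big(\rho^3+\rho'^3+V(M)^3+V(M')^3\big)\lesssim 1
\end{equation}
for every configuration that comes within $1$ of the infimum at a point of $D_b$.

We turn to \eqref{eq:G2}. The hypothesis implies that $z=(x,w)\in D_b$ and $\norm{l}\leq 1$. Let $0<\eta\leq 1$. If $\Gamma$ comes within $\eta$ of the infimum at $z$, we use the same $\Gamma$ at $z\pm h$. The linear term has no second difference, so Lemma \ref{lem:U} and \eqref{eq:moments} give
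\begin{equation*}
\begin{split}
  \Delta_hG(z)&\leq 2\eta+\E\big(\Delta_kU_a(x+M-a)+325\,\Delta_lU_a(w+M')\big)\\
  &\lesssim\eta+\omega(k)+\omega(l).
\end{split}
\end{equation*}

For the opposite bound, let $\Gamma^\pm=(a^\pm,M^\pm,M'^{\pm})$ come within $\eta$ of the infimum at $z\pm h$. With one new sign $\eps_0$, form the configuration
\begin{equation*}
  \Gamma:=(a^{\eps_0},\ \eps_0k+M^{\eps_0},\ \eps_0l+M'^{\eps_0}).
\end{equation*}
The first three terms of $J_\Gamma(z)$ are exactly the averages of the corresponding terms of $J_{\Gamma^+}(z+h)$ and $J_{\Gamma^-}(z-h)$. The last two are estimated by \eqref{eq:concat} and \eqref{eq:moments}. Hence
\begin{equation*}
  G(z)\leq\tfrac12\big(G(z+h)+G(z-h)\big)+\eta+C\big(\omega(k)+\omega(l)\big)
\end{equation*}
with $C\lesssim 1$. Let $\eta\to 0$ in both estimates.
\end{proof}

\section{Approximate extension at a single scale}\label{sec:single}

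\begin{proposition}\label{prop:single}
Let $\Omega:=\{x\in\X:\dist(x,A_0)<4\}$. There is a map $F:\Omega\to\Y$ such that
\begin{align}
  \norm{F(x)-f(b)}&\lesssim 1&&\text{if }b\in A_0\text{ and }\norm{x-b}<4,\label{eq:F1}\\
  \norm{F(x)-F(x')}&\lesssim n^\theta\norm{x-x'}^\alpha&&\text{if }x,x'\in\Omega\text{ and }\norm{x-x'}\leq 1.\label{eq:F2}
\end{align}
\end{proposition}

The same statement is trivially true if $A_0$ has at most one point.

\begin{proof}
We differentiate $G$ in its second variable at $w=0$. Fix $x\in\Omega$. For $l\in\Y^*$ and integers $i$ with $\norm{2^{-i}l}\leq 1$, put
\begin{equation*}
  d_i(l):=2^i\big(G(x,2^{-i}l)-G(x,0)\big).
\end{equation*}
By \eqref{eq:G2}, for $i\geq 0$,
\begin{equation*}
  \abs{d_i(l)-d_{i+1}(l)}=2^i\abs{\Delta_{(0,2^{-i-1}l)}G(x,2^{-i-1}l)}\lesssim 2^{i(1-q')}\omega(l).
\end{equation*}
As $q'>1$, the limit $d(l):=\lim_id_i(l)$ exists, and
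\begin{equation}\label{eq:taylor}
  \abs{G(x,l)-G(x,0)-d(l)}\lesssim\omega(l)\qquad\text{for }\norm{l}\leq 1.
\end{equation}
Clearly $d(2l)=2d(l)$. Moreover, $d_i(l)+d_i(l')-2d_i(\frac{l+l'}2)$ is $2^i$ times a second difference with step $(0,2^{-i-1}(l-l'))$, so it tends to zero. Thus $d$ is additive. If $b\in A_0$ and $\norm{x-b}<4$, then \eqref{eq:G1} and \eqref{eq:taylor} give
\begin{equation*}
  \abs{d(l)-\pair{f(b)}{l}}\lesssim 1\qquad\text{for }\norm{l}\leq 1.
\end{equation*}
An additive function that is bounded on the unit ball is linear and continuous. Since $\Y$ is reflexive, $d(l)=\pair{F(x)}{l}$ for some $F(x)\in\Y$, and \eqref{eq:F1} holds.

Now let $x,x'\in\Omega$ with $0<\delta:=\norm{x-x'}\leq 1$, and let $\norm{l}\leq 1$. The four points $(x,0)$, $(x,l)$, $(x',0)$, $(x',l)$ lie in a common set $D_b$. With $z$ their average and $k:=(x-x')/2$,
\begin{equation*}
  G(x,l)-G(x,0)-G(x',l)+G(x',0)=\Delta_{(k,l/2)}G(z)-\Delta_{(k,-l/2)}G(z).
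\end{equation*}
From \eqref{eq:G2} and \eqref{eq:taylor}, we deduce that
\begin{equation}\label{eq:mixed}
  \abs{\pair{F(x)-F(x')}{l}}\lesssim\omega(x-x')+\omega(l).
\end{equation}
It remains to choose the length of $l$ and take the supremum over its direction.

If $\delta\leq n^{-1/p}$, take $\norm{l}=n^{1/p-1/q'}\delta\leq 1$. Both terms on the right of \eqref{eq:mixed} are at most $n^{2/p-1}\delta^2$, and hence
\begin{equation*}
  \norm{F(x)-F(x')}\lesssim n^{1/p-1/q}\delta\leq n^{\alpha/p-1/q}\delta^\alpha.
\end{equation*}
If $n^{-1/p}<\delta\leq 1$, take $\norm{l}=\delta^{p/q'}$. Both terms are at most $\delta^p$, and since $\alpha\geq p/q$,
\begin{equation*}
  \norm{F(x)-F(x')}\lesssim\delta^{p/q}\leq n^{\alpha/p-1/q}\delta^\alpha.\qedhere
\end{equation*}
\end{proof}

\section{Combining the scales}\label{sec:scales}

We return to an arbitrary nonempty set $A\subseteq\X$ and a map $f:A\to\Y$ with $\alpha$-H\"older constant at most $1$. The following Whitney type construction, in the tradition of \cite{JLS,LN}, allows each point of $A$ to skip up to $m$ consecutive scales.

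\begin{proposition}\label{prop:glue}
Let $n\geq 1$, and let $m\geq 0$ be an integer. Suppose that for each $k\in\Z$ we have a $2^k$-separated set $A_k\subseteq A$, possibly empty, such that
\begin{enumerate}
  \item\label{it:g1} $\abs{A_k\cap B(a,2^{k+j})}\leq e^{(j+4)n}$ for all $a\in A_k$ and integers $j\geq 0$;
  \item\label{it:g2} for all $a\in A$ and $k\in\Z$, there is an integer $i\in[k,k+m]$ with $\dist(a,A_i)\leq 2^i$.
\end{enumerate}
Then $f$ has an extension to $\X$ with $\alpha$-H\"older constant $\lesssim n^\theta+2^{m}$.
\end{proposition}

\begin{proof}
We may assume that $A$ is closed, because \eqref{it:g2} passes to the closure. The map $x\mapsto 2^{-\alpha k}f(2^kx)$ has $\alpha$-H\"older constant at most $1$ on the $1$-separated set $2^{-k}A_k$, so it is $1$-Lipschitz there. Rescaling Proposition \ref{prop:single}, we get maps $F_k$ on $\Omega_k:=\{x:\dist(x,A_k)<4\cdot 2^k\}$ such that
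\begin{align}
  \norm{F_k(x)-f(b)}&\lesssim 2^{\alpha k}&&\text{if }b\in A_k,\ \norm{x-b}<4\cdot 2^k,\label{eq:Fk1}\\
  \norm{F_k(x)-F_k(x')}&\lesssim n^\theta\norm{x-x'}^\alpha&&\text{if }x,x'\in\Omega_k,\ \norm{x-x'}\leq 2^k.\label{eq:Fk2}
\end{align}
For $x\notin A$, define
\begin{equation*}
  \chi_k(x):=\min\big(1,(3-2^{-k}\dist(x,A_k))_+\big),\qquad
  \varphi_k:=\chi_k\prod_{i<k}(1-\chi_i),
\end{equation*}
with $\chi_k:=0$ if $A_k$ is empty. We set $F:=\sum_k\varphi_kF_k$ outside $A$, and $F:=f$ on $A$.

Fix $x\notin A$. Choose $k_0$ with $2^{k_0-2}\leq\dist(x,A)<2^{k_0-1}$, and $a\in A$ with $\norm{x-a}<2^{k_0-1}$. On the ball $W:=B(x,2^{k_0-4})$ we have $\dist(\cdot,A)\geq 3\cdot 2^{k_0-4}$, so $\chi_k=0$ on $W$ for all $k\leq k_0-4$. By \eqref{it:g2}, there is an $i\in[k_0,k_0+m]$ with $\dist(a,A_i)\leq 2^i$, and then $\chi_i=1$ on $W$. Consequently, only the indices $k_0-3\leq k\leq k_0+m$ contribute on $W$, and $\sum_k\varphi_k=1$ there. Each $\varphi_k$ is Lipschitz on $W$ with constant at most $\sum_{j\geq k_0-3}2^{-j}=2^{4-k_0}$.

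Let $x'\in W$ and $\delta:=\norm{x-x'}$. Consider an index $k$ for which $\varphi_k(x)$ or $\varphi_k(x')$ is nonzero. Then $\delta\leq 2^{k-1}$, so both points lie in $\Omega_k$. A point $b\in A_k$ with $\norm{x'-b}<4\cdot 2^k$ satisfies $\norm{b-a}\lesssim 2^k$, and \eqref{eq:Fk1} gives $\norm{F_k(x')-f(a)}\lesssim 2^{\alpha k}$. Taking $x'=x$, we find in particular that
\begin{equation}\label{eq:near}
  \norm{F(x)-f(a)}\lesssim 2^{\alpha(k_0+m)}\lesssim 2^{m}\dist(x,A)^\alpha.
\end{equation}
In general, summing over the indices just considered,
\begin{equation*}
  F(x)-F(x')=\sum_k\varphi_k(x)\big(F_k(x)-F_k(x')\big)+\sum_k\big(\varphi_k(x)-\varphi_k(x')\big)\big(F_k(x')-f(a)\big).
\end{equation*}
By \eqref{eq:Fk2} and $\delta\leq 2^{k_0}$,
\begin{equation*}
  \norm{F(x)-F(x')}\lesssim n^\theta\delta^\alpha+2^{-k_0}\delta\sum_{k\leq k_0+m}2^{\alpha k}\lesssim(n^\theta+2^{m})\delta^\alpha.
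\end{equation*}

In the remaining cases, where $x\in A$ or $x'\notin W$, both $x$ and $x'$ are at distance $O(\norm{x-x'})$ from $A$. We then compare $F(x)$ and $F(x')$ with the values of $f$ at nearby points of $A$, using \eqref{eq:near}. This gives $\norm{F(x)-F(x')}\lesssim 2^m\norm{x-x'}^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $A$ is $\lambda$-doubling, and let $A_k$ be a maximal $2^k$-separated subset of $A$. A ball of radius $2^{k+j}$ in $A$ is covered by $\lambda^{j+2}$ balls of radius $2^{k-2}$, each containing at most one point of $A_k$. So Proposition \ref{prop:glue} applies with $n=2\log\lambda$ and $m=0$.

Suppose next that $\abs{A}\leq N$, and let $n\geq 1$ be a parameter. For $a\in A$ and $i\in\Z$, put
\begin{equation*}
  h_a(i):=\log\abs{A\cap B(a,2^i)}\in[0,\log N].
\end{equation*}
We call the scale $k$ {\em good} for $a$ if
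\begin{equation*}
  h_a(k-2+t)\leq h_a(k-2)+tn\qquad\text{for all integers }t\geq 0.
\end{equation*}
Let $A_k$ be a maximal $2^k$-separated subset of the set of points for which $k$ is good.

To check condition \eqref{it:g1} of Proposition \ref{prop:glue}, let $a\in A_k$ and $E:=A_k\cap B(a,2^{k+j})$. Choose $b_0\in E$ that minimises $h_b(k-2)$ over $b\in E$. The balls $B(b,2^{k-2})$, $b\in E$, are disjoint and contained in $B(b_0,2^{k+j+2})$. Since $k$ is good for $b_0$,
\begin{equation*}
  \log\abs{E}\leq h_{b_0}(k+j+2)-h_{b_0}(k-2)\leq(j+4)n.
\end{equation*}

To check condition \eqref{it:g2}, let $a\in A$ and $k\in\Z$, and choose an integer $i\geq k$ that maximises $h_a(i-2)-ni$. Then $i$ is good for $a$, so $\dist(a,A_i)\leq 2^i$. Also,
\begin{equation*}
  n(i-k)\leq h_a(i-2)-h_a(k-2)\leq\log N.
\end{equation*}
Thus \eqref{it:g2} holds with $m=\lfloor n^{-1}\log N\rfloor$, and $f$ has an extension with constant
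\begin{equation*}
  \lesssim n^\theta+2^{n^{-1}\log N}.
\end{equation*}
If $\theta=0$, take $n=\log N$. If $\theta>0$, take $n=2\log N/(\theta\log\log N)$; then the second term is at most $(\log N)^{\theta/2}\lesssim n^\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
All upper bounds are cases of Theorem \ref{thm:main}; for \eqref{it:c3} we use $p=1$ and $q=2$. The lower bounds are known, and we state the results needed.

For $\Y=\ell_2$, the lower bound in \eqref{it:c1} is the left side of \eqref{eq:MP}, which is \cite[Theorem 3]{JL}. A general $\Y$ as in \eqref{it:c1} has an equivalent uniformly convex norm, hence nontrivial Rademacher type. It therefore contains uniformly complemented, uniformly isomorphic copies of all $\ell_2^d$, and this gives $e_N(\ell_p,\Y)\gtrsim e_N(\ell_p,\ell_2)$ with a constant depending on $\Y$; see \cite{FTJ} and \cite[Section 1.3]{NRab}.

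For \eqref{it:c2}, for every $d$ there are a subspace $\Y_d\subseteq\ell_p^d$, a set of $d^{O(d)}$ points in $\Y_d$, and a $1$-Lipschitz map from this set into $\Y_d$, all of whose extensions $\ell_p^d\to\Y_d$ have Lipschitz constant $\gtrsim d^{\abs{1/p-1/2}}$. This combines results of Sobczyk \cite{Sob} and Lindenstrauss \cite{Lin} with the discretisation of \cite{JL}; see \cite[Section 1.2.1]{NRen}. Take $d\asymp\log N/\log\log N$.
\end{proof}

\section{Concluding remarks}

The bound $n^{1/p-1/q}$ for Lipschitz maps arose as a product of two factors. The source contributes $n^{1/p-1/2}$ through the functionals $\xi_{ab}$, and the target contributes $n^{1/2-1/q}$ through the differences $f(a)-f(b)$. These are also the orders of growth found for the two paraproducts in \cite{Hyt}. When $p=q=2$, both factors disappear, and we recover the extension theorem of \cite{Ball,NPSS} for finite sets without using Markov chains.

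Corollary \ref{cor:sharp} shows that Theorem \ref{thm:main}\eqref{it:finite} cannot be improved when $q=2$ or $p=2$. The factor $\log\log N$ has no counterpart for doubling sets. Indeed, the space $\Y_d\subseteq\ell_p^d$ above is $e^{O(d)}$-doubling, and every retraction of $\ell_p^d$ onto it has Lipschitz constant $\gtrsim d^{\abs{1/p-1/2}}$ \cite{Lin,Sob}. So Theorem \ref{thm:main}\eqref{it:doubling} is optimal for the pairs of exponents $(p,2)$ with $1<p<2$ and $(2,q)$ with $2<q<\infty$.

Since all subsets of a $d$-dimensional space are $5^d$-doubling, the theorem also gives the bound $O(d^{1/p-1/q})$ for arbitrary subsets of a $d$-dimensional source. In particular, the general bound $O(d)$ of \cite{JLS} improves by a power for every uniformly convex target.

We make no claim of optimality when $p<2<q$ or $\alpha<1$, nor for the particular targets $\ell_r$ with $r>2$. Targets without martingale cotype, such as $\ell_1$, are outside the scope of Theorem \ref{thm:main}, and it does not decide the true order of growth in \eqref{eq:LN} for arbitrary Banach spaces.

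\begin{thebibliography}{99}

\bibitem{ALM} D. Azagra, E. Le Gruyer and C. Mudarra, Kirszbraun's theorem via an explicit formula, {\em Canad. Math. Bull.} 64 (2021), 142--153.

\bibitem{Ball} K. Ball, Markov chains, Riesz transforms and Lipschitz maps, {\em Geom. Funct. Anal.} 2 (1992), 137--172.

\bibitem{BDR} A. Block, Y. Dagan and A. Rakhlin, Majorizing measures, sequential complexities, and online learning, in {\em Proceedings of the 34th Conference on Learning Theory}, 2021.

\bibitem{Burk} D. L. Burkholder, Distribution function inequalities for martingales, {\em Ann. Probab.} 1 (1973), 19--42.

\bibitem{FTJ} T. Figiel and N. Tomczak-Jaegermann, Projections onto Hilbertian subspaces of Banach spaces, {\em Israel J. Math.} 33 (1979), 155--171.

\bibitem{Hyt} T. Hyt\"onen, Singular integrals in uniformly convex spaces, arXiv preprint, October 2023.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, {\em Analysis in Banach spaces, Vol. I}, Springer, 2016.

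\bibitem{JL} W. B. Johnson and J. Lindenstrauss, Extensions of Lipschitz mappings into a Hilbert space, {\em Contemp. Math.} 26 (1984), 189--206.

\bibitem{JLS} W. B. Johnson, J. Lindenstrauss and G. Schechtman, Extensions of Lipschitz maps into Banach spaces, {\em Israel J. Math.} 54 (1986), 129--138.

\bibitem{KRT} H. K\"onig, J. R. Retherford and N. Tomczak-Jaegermann, On the eigenvalues of $(p,2)$-summing operators and constants associated with normed spaces, {\em J. Funct. Anal.} 37 (1980), 88--126.

\bibitem{LN} J. R. Lee and A. Naor, Extending Lipschitz functions via random metric partitions, {\em Invent. Math.} 160 (2005), 59--95.

\bibitem{Lewis} D. R. Lewis, Finite dimensional subspaces of $L_p$, {\em Studia Math.} 63 (1978), 207--212.

\bibitem{Lin} J. Lindenstrauss, On nonlinear projections in Banach spaces, {\em Michigan Math. J.} 11 (1964), 263--287.

\bibitem{MP} M. B. Marcus and G. Pisier, Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes, {\em Acta Math.} 152 (1984), 245--301.

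\bibitem{MN06} M. Mendel and A. Naor, Some applications of Ball's extension theorem, {\em Proc. Amer. Math. Soc.} 134 (2006), 2577--2584.

\bibitem{Naor01} A. Naor, A phase transition phenomenon between the isometric and isomorphic extension problems for H\"older functions between $L_p$ spaces, {\em Mathematika} 48 (2001), 253--271.

\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces, {\em Duke Math. J.} 134 (2006), 165--197.

\bibitem{NRab} A. Naor and Y. Rabani, On Lipschitz extension from finite subsets, {\em Israel J. Math.} 219 (2017), 115--161. Numbering as in arXiv:1506.04398.

\bibitem{NRen} A. Naor and K. Ren, Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$, {\em Ars Inven. Anal.} (2026), Paper No. 2; arXiv:2502.10543.

\bibitem{Pisier75} G. Pisier, Martingales with values in uniformly convex spaces, {\em Israel J. Math.} 20 (1975), 326--350.

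\bibitem{RST} A. Rakhlin, K. Sridharan and A. Tewari, Sequential complexities and uniform martingale laws of large numbers, {\em Probab. Theory Related Fields} 161 (2015), 111--153.

\bibitem{Sob} A. Sobczyk, Projections in Minkowski and Banach spaces, {\em Duke Math. J.} 8 (1941), 78--106.

\bibitem{SST} N. Srebro, K. Sridharan and A. Tewari, On the universality of online mirror descent, in {\em Advances in Neural Information Processing Systems} 24, 2011.

\end{thebibliography}

\end{document}
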